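\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Hyperbolic NLS]{Large self-similar waves and finite mass blow-up for the hyperbolic NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The singular self-similar waves found by Kevrekidis, Nahmod and Zeng for the hyperbolic cubic NLS in 2D have small amplitude and infinite mass. We first determine the exact range of amplitudes for which such waves exist. We then construct Schwartz solutions that blow up in finite time, for the hyperbolic cubic NLS in 3D with two focusing directions and for the hyperbolic quintic NLS in 2D. The rate is self-similar up to a double logarithm, and the set of singular cross-sections can be any nonempty compact set.
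\end{abstract}
\maketitle

\section{Introduction}

The envelope of a light pulse in a Kerr medium with normal dispersion obeys a nonlinear Schr\"odinger equation with an indefinite dispersive part. In a planar waveguide the model is
\begin{equation}\label{2D}
iu_t+u_{xx}-u_{yy}+|u|^2u=0,\qquad (x,y)\in\R^2 .
\end{equation}
In a bulk medium it is the case $d=2$ of
\begin{equation}\label{H}
iu_t+\Delta_xu-u_{yy}+|u|^{4/d}u=0,\qquad (x,y)\in\R^d\times\R,\quad d\in\{1,2\}.
\end{equation}
The case $d=1$ is the quintic version of \eqref{2D}. Ghidaglia and Saut developed the local theory for such equations and excluded localized standing waves \cite{GS1,GS2}. Since the energy has no sign, little is known about large solutions; see the survey \cite{SW}.

Kevrekidis, Nahmod and Zeng \cite{KNZ} used hyperbolic coordinates to construct bounded standing waves of \eqref{2D}, and self-similar waves that become singular like $|t|^{-1/2}$. The latter have small amplitude and infinite mass. They proposed the 3D equation with two focusing directions as the next case to study. Further special solutions appear in \cite{Lu,CF}. Some of those in \cite{CF} blow up, but they are not localized either.

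Whether a smooth localized solution of \eqref{H} can blow up has long been debated in the physical literature. Modulation theory, virial arguments and simulations indicate that normal dispersion splits a pulse before it collapses \cite{FMP,B}, while collapse of long tubular packets is reported in \cite{ZLM}. To our knowledge, no rigorous answer was available.

We address both restrictions in the self-similar theorem of \cite{KNZ}. Theorem \ref{main1} replaces smallness by a necessary and sufficient condition. Theorem \ref{main2}, our principal result, shows that \eqref{H} has Schwartz solutions that blow up in finite time. Thus normal dispersion does not always arrest collapse.

The solutions are modelled on $U(t-h(y),x)$. Here $U$ is a log-log solution of the mass-critical NLS in $x$, and the delay $h\ge0$ vanishes to infinite order. There are two obstacles. The term $u_{yy}$ loses derivatives, and energy estimates near $U$ lose more than any power of $|t|$. We overcome them with an almost sharp bound for the linearized flow around $U$, and by switching the delay on through a force that is smaller than all these losses.

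Several ingredients come from earlier work. Cross-sections with their own collapse times appear formally in \cite{FMP}. A blow-up time depending on position is used for other equations in \cite{MRS,CMZ}. Log-log solutions were lifted to higher-dimensional elliptic equations, by means of rotational symmetry, starting with \cite{R}. Our last step is Merle's backward compactness argument \cite{M}.

\section{Self-similar and log-log solutions}

\subsection*{Radial self-similar waves}
Let $a=|x^2-y^2|^{1/2}$ and $\mu\in\R$. As in \cite{KNZ}, consider solutions of \eqref{2D} of the form
\[
u=t^{-1/2}e^{-i\mu\log t}\,v(a/\sqrt t),\qquad t>0,
\]
with one profile $v=e^{ia^2/8}w_f(a)$ for $|x|>|y|$ and another, $v=e^{-ia^2/8}w_d(a)$, for $|x|<|y|$. The equations for $w_f$ and $w_d$ are
\begin{align}
w''+\tfrac1aw'+\big(\tfrac{a^2}{16}+\mu\big)w+w^3&=0,\tag{F}\\
w''+\tfrac1aw'+\big(\tfrac{a^2}{16}-\mu\big)w-w^3&=0.\tag{D}
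\end{align}
The data $w(0)=v_0\in\R$, $w'(0)=0$ determine unique local solutions, which depend continuously on $v_0$. When both are global, they form a $C^1$ weak solution of \eqref{2D}; see \cite{KNZ}.

\begin{theorem}[Main Theorem 1]\label{main1}
For each $\mu\in\R$, equation {\rm(D)} has exactly one positive solution $W$ on $[0,\infty)$ with $W'(0)=0$. It is increasing, $W(a)=a/4+O(1)$, and $v_*:=W(0)$ satisfies $v_*^2>-\mu$.
\begin{enumerate}
\item If $0<|v_0|<v_*$, then $w_f$ and $w_d$ are global, and as $a\to\infty$
\[
w_{f,d}(a)=\frac{r_{f,d}}a\cos\Big(\frac{a^2}8\pm2\mu\log a+\theta_{f,d}\Big)+O(a^{-3}),\qquad r_{f,d}\ne0,
\]
with the upper sign for $w_f$.
\item If $|v_0|>v_*$, then $|w_d|$ tends to infinity at a finite value of $a$.
\end{enumerate}
Hence a radial self-similar wave with bounded profile exists if and only if $|v_0|<v_*$.
\end{theorem}

\subsection*{Log-log solutions}
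Put $p=1+4/d$ and $f(u)=|u|^{p-1}u$. Let $Q$ be the positive radial ground state of $\Delta Q-Q+f(Q)=0$ in $\R^d$. For functions on $\R^d$, radial has its Euclidean meaning (even, if $d=1$). For small $t<0$ write
\[
\ell=\log(1/|t|),\qquad L=\log\ell .
\]
We use the following known result.

\begin{theorem}[Merle--Rapha\"el]\label{MR}
For $d=1,2$, the equation $iU_t+\Delta U+f(U)=0$ has a radial solution $U\in C^\infty([-T_0,0);\mathcal S(\R^d))$ of the form
\[
U(t,x)=\lambda^{-d/2}e^{i\gamma}V(t,x/\lambda),\qquad V=Q_b+\eps,
\]
where $\lambda>0$, $b>0$ and $\gamma$ are $C^1$ functions of $t$. With $ds=\lambda^{-2}dt$ and some $c>0$, as $t\uparrow0$,
\begin{gather}
\lambda^2\sim2\pi|t|/L,\qquad b\to0,\label{law}\\
\|\nabla\eps\|_{L^2}+|\lambda_s/\lambda+b|+|b_s|+|\gamma_s-1|\lesssim e^{-c/b}.\label{mod}
\end{gather}
The profile $Q_b$ is supported in $|z|\le2/b$, and
\begin{equation}\label{Qb}
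\sup_z e^{|z|/2}\big|\nabla^k\big(Q_b-Q+\tfrac{ib}4|z|^2Q\big)\big|=o(b),\qquad k=0,1,2.
\end{equation}
\end{theorem}

Any radial Schwartz datum with negative energy and mass slightly above that of $Q$ gives such a solution near its blow-up time. For \eqref{law} see \cite{MR1,MR2}. Estimate \eqref{Qb} is \cite[Proposition 1]{MR2}, integrated in $b$. Estimate \eqref{mod} combines \cite[Lemma 5]{MR2} with the pointwise bounds on $\eps$ and $\lambda$ in \cite{PR,CR}; see also the review in \cite{Fan}. The first log-log solution is due to Perelman \cite{P}. For $d=2$ the theory uses a spectral property verified with computer assistance in \cite{FMR}.

\begin{theorem}[Main Theorem 2]\label{main2}
Let $d\in\{1,2\}$ and let $K\subset\R$ be nonempty and compact. There are $T>0$ and a solution $u\in C^\infty([-T,0);\mathcal S(\R^{d+1}))$ of \eqref{H} with the following properties.
\begin{enumerate}
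\item As $t\uparrow0$, we have $\|\nabla u(t)\|_{L^2}\to\infty$ and
\[
\|u(t)\|_{L^\infty}\sim Q(0)\Big(\frac{\log\log(1/|t|)}{2\pi|t|}\Big)^{d/4}.
\]
\item $\sup_{y\in K}\|u(t,\cdot,y)-U(t)\|_{L^\infty}=O(|t|^A)$ for every $A$.
\item For each $\delta>0$, $u$ is bounded on $[-T,0)\times\R^d\times\{\dist(y,K)\ge\delta\}$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $d=2$, the profile $Q_b$ is a rescaled and truncated solution of {\rm(F)} with $\mu=-1/(2b)$, multiplied by a quadratic phase. So the singular cross-sections are focusing self-similar waves with a slowly drifting parameter $\mu$.
\end{remark}

Section \ref{s3} proves Theorem \ref{main1}. Sections \ref{s4} and \ref{s5}, with the Appendix, prove Theorem \ref{main2}.

\section{Radial self-similar waves of large amplitude}\label{s3}

By symmetry we take $v_0>0$. Let $P(a)=a^2/16-\mu$ and $k=\sqrt{\max(P,0)}$.

\subsection*{The threshold solution of (D)}
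The Keller--Osserman estimate \cite{O} gives a universal bound $C_0$, at the center of a unit disc, for continuous $z\ge0$ satisfying $\Delta z\ge z^3$ weakly in that disc. Apply it to $(w-k(a+1))_+$, regarded as a function of the Euclidean radius in $\R^2$. For any solution of (D) this gives
\begin{equation}\label{KO}
w(a)\le k(a+1)+C_0\quad\text{if $a\ge1$ and $w$ exists on $[0,a+1]$.}
\end{equation}
Since $(aw')'=aw(w^2-P)$, we obtain a blow-up criterion:

\smallskip
$(*)$ If $w'(a_0)\ge0$ and $w(a_0)>k(a_0+2)+C_0$, then $w$ increases from $a_0$ on and becomes infinite no later than $a_0+2$.
\smallskip

Let $\mathcal A$ be the open set of $v_0>0$ for which $w'$ is negative somewhere. It contains all small $v_0$, because the linearization of (D) at zero oscillates. By $(*)$ it contains no large $v_0$. Let $v_*$ be the least positive number outside $\mathcal A$, and $W$ the corresponding solution. Then $Z=W'\ge0$ satisfies
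\[
Z''+\tfrac1aZ'+(P-3W^2-a^{-2})Z=-\tfrac a8W<0,
\]
so $Z$ cannot vanish at any $a>0$. Also $2W''(0)=v_*(v_*^2+\mu)>0$. Indeed, equality would give $W^2-P=-a^2/16+o(a^2)$, and hence $W'<0$ near $0$.

Thus $W'/a$ is positive up to $a=0$. The formula $w'/a=a^{-2}\int_0^aa'w(w^2-P)\,da'$ shows that on compact intervals this persists for $v_0$ near $v_*$. If $W$ blew up at a finite point, $(*)$ would place all these $v_0$ outside $\mathcal A$, contrary to minimality. So $W$ is global.

The positive function $\sqrt aW$ solves $g''+(P-W^2+\frac1{4a^2})g=0$. By Sturm comparison, $P-W^2\le\pi^2$ somewhere in $[a-1,a]$. Hence $W(a)^2\ge P(a-1)-\pi^2$. With \eqref{KO}, this gives $W=a/4+O(1)$.

\subsection*{The other solutions of (D)}
We divide by $W$, as in \cite{LM}. The quotient $\phi=w/W$ satisfies
\[
(aW^2\phi')'+aW^4\phi(1-\phi^2)=0,
\]
and therefore
\[
\Big(\frac{\phi'^2}{W^2}-\frac{(1-\phi^2)^2}2\Big)'=-\Big(\frac2a+\frac{6W'}W\Big)\frac{\phi'^2}{W^2}\le0 .
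\]
It follows that $|1-\phi^2|\ge|1-\phi(0)^2|$. If $\phi(0)>1$, then $\phi$ is increasing and $w\ge\phi(0)W$. By \eqref{KO}, $w$ cannot be global, which proves (2). If $\phi(0)<1$, then $|\phi|\le\phi(0)$. So $w$ is global, and $|w|\le\kappa a/4$ for large $a$ and some $\kappa<1$.

\subsection*{Asymptotics for (F) and (D)}
Solutions of (F) are global, by Gronwall's inequality for $1+w'^2+w^4/2$. We use the variables and energy of \cite{KNZ}. With $s=a^2/2$, $g=\sqrt s\,w$, and the upper sign for (F),
\[
g_{ss}+\Big(\frac1{16}+\frac1{4s^2}\pm\frac\mu{2s}\Big)g\pm\frac{g^3}{2s^2}=0 .
\]
The energy $E=\frac12g_s^2+(\frac1{32}+\frac1{8s^2}\pm\frac\mu{4s})g^2\pm\frac{g^4}{8s^2}$ satisfies
\[
E_s=O(s^{-2})g^2\mp\frac{g^4}{4s^3}.
\]
In case (D) we have $g^2\le\kappa^2s^2/8$. So in both cases $E\ge\frac12g_s^2+\frac1{64}g^2$ for large $s$.

For (F), $E_s\le Cs^{-2}E$, so $E$ is bounded. For (D), $E_s\le(2\kappa^2s^{-1}+Cs^{-2})E$, so $E\lesssim s^{2\kappa^2}$. Inserting these bounds in the formula for $E_s$ shows that $E_s/E$ is integrable. Hence $E$ has a finite positive limit, and
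\[
g_{ss}+\big(\tfrac1{16}\pm\tfrac\mu{2s}\big)g=O(s^{-2}).
\]
The homogeneous equation is the Coulomb wave equation. It has the solution $e^{i(s/4\pm\mu\log s)}(1+O(1/s))$ and its conjugate. Variation of constants gives (1), with $r_{f,d}\neq0$ because $\lim E>0$. Statements (1) and (2) imply the uniqueness of $W$. \qed

\section{The linearized flow around the log-log solution}\label{s4}

We study the real-linear equation
\begin{equation}\label{lin}
iw_t+\Delta w+f'(U)w=0 .
\end{equation}
Write $\la g_1,g_2\ra=\operatorname{Re}\int g_1\bar g_2$. The constants $c,C>0$ may change from line to line, and we decrease $T_0$ when needed.

Let $\tilde b=-\lambda_s/\lambda$. By \eqref{mod}, $\tilde b\sim b$ and $(\log b)_s=o(\tilde b)$. So $\lambda$ decreases, and $b$ is constant on $[2t,t]$ up to a factor $1+o(1)$. Integrating $(\lambda^2)_t=-2\tilde b$ over this interval gives $b\sim\pi/L$. In particular, the right side of \eqref{mod} is $O(\ell^{-c})$, which is smaller than every power of $b$.

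\begin{lemma}\label{H2}
We have $\|\nabla^2U\|_{L^2}\lesssim\ell^2\lambda^{-2}$. There is $q>2$ such that $\|\eps\|_*\lesssim\ell^{-c}$, where $\|g\|_*=\|g\|_{L^\infty}+\|\nabla g\|_{L^q}$.
\end{lemma}

\begin{proof}
We use a modified energy, in the spirit of \cite{PTV}. Since each $\p_jU$ solves \eqref{lin},
\[
\frac d{dt}\Big(\|\nabla^2U\|_{L^2}^2-\sum_j\la f'(U)\p_jU,\p_jU\ra\Big)=-\sum_j\la f''(U)[U_t,\p_jU],\p_jU\ra .
\]
Fix $t$ and let $D=\lambda(t)^{-2}+\sup_{\sigma\le t}\|\nabla^2U(\sigma)\|_{L^2}$. By the Gagliardo--Nirenberg inequality, on $[-T_0,t]$ the sum on the left is $O(\lambda(t)^{-2}D)$, and $\|U_t\|_{L^2}\lesssim D$.

Since $\int|U|^{p+1}dx\lesssim\lambda^{-2}$, we can split $[-T_0,t]$ into $O(\ell L)$ intervals on which $\|U\|_{L^{p+1}_{t,x}}$ is small. On each of them, Strichartz estimates for \eqref{lin} bound $\nabla U$ and $U_t$ in $L^{p+1}_{t,x}$ by $C/\lambda(t)$ and $CD$. By H\"older's inequality, each interval contributes $O(\lambda(t)^{-2}D)$ to the integral of the right side. Thus $D^2\lesssim\ell L\lambda^{-2}D$, which is the first claim.

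We now have $\|\eps\|_{L^2}\lesssim1$, $\|\nabla\eps\|_{L^2}\lesssim\ell^{-c}$ and $\|\nabla^2\eps\|_{L^2}\lesssim\ell^2$. Interpolating the last two bounds gives $\|\nabla\eps\|_{L^q}\lesssim\ell^{-c}$ for $q$ close to $2$. Interpolating this with the first gives the $L^\infty$ bound.
\end{proof}

The norm $\|\cdot\|_*$ is an algebra norm, and it controls multiplication on $H^1(\R^d)$. The lemma also gives $\|U(t)\|_{L^\infty}\sim Q(0)\lambda^{-d/2}$.

Define $\|g\|_{k,\tau}=\|(1-\tau\Delta)^{k/2}g\|_{L^2}$. By scaling, for $k=1,3$,
\begin{equation}\label{prod}
\|g\|_{L^\infty}\lesssim\tau^{-d/4}\|g\|_{2,\tau},\qquad
\|g_1\cdots g_p\|_{k,\tau}\lesssim\tau^{-1}\|g_1\|_{k,\tau}\prod_{j\ge2}\|g_j\|_{\max(k,2),\tau}.
\end{equation}

The next result says that, up to a subpolynomial factor, no radial solution of \eqref{lin} grows faster than $U_t$.

\begin{proposition}\label{linear}
There are $\alpha\in(0,1)$ and $C$ such that, with $G(t)=\exp(C\ell^\alpha)$, every radial solution of \eqref{lin} satisfies
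\begin{equation}\label{flow}
|t|\,\|w(t)\|_{k,|t|}\le G(t)\,|t'|\,\|w(t')\|_{k,|t'|}
\end{equation}
for $-T_0\le t'\le t<0$ and $k=1,3$. Moreover,
\begin{equation}\label{Ut}
\|\p_t^jU(t)\|_{3,|t|}\le G(t)|t|^{-j},\qquad j=0,1,2.
\end{equation}
\end{proposition}

\begin{proof}
By density we may assume that $w$ is Schwartz.

\emph{Step 1: energy and phase.} We remove the quadratic phase of $Q_b$ on a large ball. This is a version of the mixed energy--virial method of \cite{RS}. Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For large $A$, define a bounded function $\varphi$ by $\varphi(0)=0$ and $\nabla\varphi=z\chi(|z|/A)$. Then $\nabla^2\varphi\le\mathrm{Id}$ and $|\nabla\Delta\varphi|\lesssim1/A$. Set
\[
w=\lambda^{-d/2}e^{i\gamma}(e^{i\Theta}g)(s,x/\lambda),\qquad\Theta=-\tfrac b2\varphi,\qquad N=\|g\|_{H^1}.
\]
The quantities $N$ and $\|w\|_{1,|t|}$ agree up to a factor $CL^{1/2}$. With $X=\tilde bz-b\nabla\varphi$, equation \eqref{lin} becomes
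\begin{multline*}
ig_s+\Delta g-g+i(X\cdot\nabla+\tfrac12\dv X)g+f'(e^{-i\Theta}V)g\\
=(\gamma_s-1+\Theta_s+|\nabla\Theta|^2+\tilde bz\cdot\nabla\Theta)g .
\end{multline*}
For fixed $A$, the coefficient on the right is $o(b)$ in $\|\cdot\|_*$. By \eqref{Qb} and Lemma \ref{H2}, in the same norm,
\[
e^{-i\Theta}V=Q+ib\big(\tfrac12\varphi-\tfrac14|z|^2\big)Q+o(b),
\]
and the middle term vanishes for $|z|\le A$. Given $\delta>0$, take $A$ large and then $T_0$ small. With $\LL=-\Delta+1-f'(Q)$ we get
\[
g_s=-i\LL g-(X\cdot\nabla+\tfrac12\dv X)g+O_{H^1}(\delta bN).
\]
Integration by parts gives
\begin{align*}
\la\LL g,g\ra_s={}&-2\sum_{j,k}\la(\p_jX_k)\p_jg,\p_kg\ra-\la\nabla g,g\nabla\dv X\ra\\
&-\la(X\cdot\nabla f'(Q))g,g\ra+O(\delta bN^2).
\end{align*}
Here $\nabla X\ge(\tilde b-b)\mathrm{Id}$ and $|\nabla\dv X|\lesssim b/A$. Also $|X|\le|\tilde b-b||z|+b|z|1_{|z|>A}$, and $Q$ decays exponentially. Therefore
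\begin{equation}\label{en}
\la\LL g,g\ra_s\le C\delta bN^2 .
\end{equation}
Let $\rho$ be the real radial Schwartz solution of $\LL\rho=|z|^2Q$, and put $\theta=\la g,i\rho\ra$. In the same way,
\begin{equation}\label{ph}
\theta_s=-\la g,|z|^2Q\ra+O(\delta bN).
\end{equation}
We will use Weinstein's coercivity inequality for radial $g$ (see \cite{W,RS}):
\begin{equation}\label{coer}
cN^2\le\la\LL g,g\ra+C_1\big(\theta^2+\la g,Q\ra^2+\la g,|z|^2Q\ra^2\big).
\end{equation}

\emph{Step 2: the linearized virial identity.} Let $R=|t|^{1/2}L$ and $\Phi=R^2\Phi_1(x/R)$, where $\Phi_1(z)=\frac12|z|^2\chi(|z|)$. For a solution $u$ of $iu_t+\Delta u+f(u)=0$ on $\R^d$, put
\[
I_0=\int\Phi|u|^2,\qquad I_1=\operatorname{Im}\int\bar u\,\nabla\Phi\cdot\nabla u,\qquad I_2=\int\frac{|\nabla u|^2}2-\frac{|u|^{p+1}}{p+1}.
\]
Then $I_2'=0$, $I_0'-2I_1=\int\Phi_t|u|^2$, and
\begin{align*}
I_1'-4I_2={}&\operatorname{Im}\int\bar u\,\nabla\Phi_t\cdot\nabla u+2\int(\nabla^2\Phi-\mathrm{Id})(\nabla u,\nabla\bar u)\\
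&-\frac12\int\Delta^2\Phi\,|u|^2-\frac2{d+2}\int(\Delta\Phi-d)|u|^{p+1}.
\end{align*}
Let $m_j$ be the derivative of $I_j$ at $U$ in the direction $w$, and linearize these identities. The integrands on the right vanish for $|x|\le R$. Since $R/\lambda\gg2/b$, only $\eps$ contributes to $U$ on $|x|\ge R$. On that set $|U|\lesssim\ell^{-c}\lambda^{-d/2}$, and $\nabla U$ has $L^2$ norm $O(\ell^{-c}/\lambda)$. The $L^2$ norm of $U$ on $R\le|x|\le2R$ is then $O(L^C\ell^{-c})$. Applying Cauchy--Schwarz and absorbing powers of $L$, we find
\begin{equation}\label{vir}
m_0'=2m_1+O(\ell^{-c}N),\qquad m_1'=4m_2+O(\ell^{-c}N/|t|),\qquad m_2'=0 .
\end{equation}
We have $m_0=2\la\Phi U,w\ra$ and $m_2=\la\nabla U,\nabla w\ra-\la f(U),w\ra$. Rescaling, and using \eqref{Qb}, Lemma \ref{H2} and the equation for $Q$, gives
\begin{equation}\label{ident}
\lambda^{-2}m_0=\la g,|z|^2Q\ra+O(\delta bN),\qquad\lambda^2m_2=-\la g,Q\ra+o(N).
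\end{equation}
Also $|m_1|\lesssim L^CN$.

\emph{Step 3: the case $k=1$.} Let
\[
J=\la\LL g,g\ra+C_1\theta^2,\qquad D=\lambda^{-2}|m_0|+\lambda^2|m_2|.
\]
By \eqref{coer} and \eqref{ident}, $cN^2\le J+CD^2$, with constants independent of $\delta$. By \eqref{en}, \eqref{ph} and \eqref{ident},
\[
J_s\le C\delta bN^2+CND\le2C\delta bN^2+C_\delta b^{-1}D^2 .
\]
Fix $\delta$ so small that this implies $J_s\le\tilde bJ+CLD^2$. Equivalently,
\[
(\lambda J)_t\le CL\lambda^{-1}D^2 .
\]
Put $M(t)=|t'|N(t')+\sup_{[t',t]}|m_0|$. Since $m_2$ is constant and $\lambda$ decreases, $D(\sigma)\lesssim M(t)\lambda(\sigma)^{-2}$ on $[t',t]$. Integrating and using \eqref{law}, we get $\lambda J\le CL^CM^2|t|^{-3/2}$. Hence
\[
N(t)\lesssim L^CM(t)/|t| .
\]
Now integrate \eqref{vir} twice. As $t-\sigma\le|\sigma|$,
\[
M(t)\lesssim L(t')^C|t'|N(t')+\int_{t'}^t\ell(\sigma)^{-c}M(\sigma)\frac{d\sigma}{|\sigma|},
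\]
where we may assume $c<1$. Gronwall's inequality proves \eqref{flow} for $k=1$, with $\alpha=1-c$.

\emph{Step 4: higher derivatives.} The constant in $G$ may now increase from line to line. Lemma \ref{H2} gives $\|U\|_{2,|t|}\le G$, and Step 3 gives $\|U_t\|_{1,|t|}\le G/|t|$. The equation for $U$ then yields \eqref{Ut} for $j=0$.

Let $Y(t)=\sup_{[t',t]}|\sigma|\,\|w(\sigma)\|_{3,|\sigma|}$ and $Y_0=Y(t')$. By Step 3 and interpolation, $\|w\|_{2,|t|}\le G(Y_0Y)^{1/2}/|t|$. The function $w_t$ solves \eqref{lin} with source $-f''(U)[U_t,w]$. By \eqref{prod}, the source is at most $G(Y_0Y)^{1/2}|t|^{-3}$ in $\|\cdot\|_{1,|t|}$. Duhamel's formula and Step 3 give
\[
t^2\|w_t\|_{1,|t|}\le G\big(Y_0+(Y_0Y)^{1/2}\big).
\]
By \eqref{lin}, $\|w\|_{3,|t|}\le|t|\,\|w_t\|_{1,|t|}+G\|w\|_{1,|t|}$. Thus $Y\le G(Y_0+(Y_0Y)^{1/2})$, and so $Y\le GY_0$. This is \eqref{flow} for $k=3$.

Taking $w=U_t$ gives \eqref{Ut} for $j=1$. Duhamel's formula for $U_{tt}$, whose source is at most $G|t|^{-3}$ in $\|\cdot\|_{3,|t|}$, gives it for $j=2$.
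\end{proof}

\section{Finite mass blow-up solutions}\label{s5}

Let $\omega(t)=e^{-\ell L}$, so that $-\omega'/\omega=(L+1)/|t|$. Call a quantity \emph{moderate} if it is $O(\omega^{-A})$ for some $A$, and \emph{negligible} if it is $O(\omega^A)$ for every $A$.

On $\R^d$ or $\R^{d+1}$, with space variable $\mathbf x$, let $\Sigma^m$ be the Hilbert space of $g$ such that $\mathbf x^j\p^kg\in L^2$ for $|j|+|k|\le m$. The free flow is bounded on $\Sigma^m$ for bounded times. We use the standard product estimate
\begin{equation}\label{tame}
\|g_1\cdots g_q\|_{\Sigma^m}\lesssim\sum_j\|g_j\|_{\Sigma^m}\prod_{k\ne j}\|g_k\|_{L^\infty}.
\end{equation}
Since $\|U\|_{L^\infty}^{p-1}\lesssim L/|t|$, Gronwall's inequality shows that $U$ and $U_t$ are moderate in every $\Sigma^m$. Our aim is an approximate solution of \eqref{H} with negligible error.

\subsection*{The delay}
Fix $\beta\in(\alpha,1)$ and a large integer $n_0$. Put $T_n=\exp(-n^\beta)$, $\varrho(y)=\dist(y,K)$, and
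\[
\Omega_{n_0}=\{\varrho>\tfrac1{n_0+1}\},\qquad\Omega_n=\{\tfrac1{n+1}<\varrho\le\tfrac1n\}\quad(n>n_0).
\]
Take the indicator of the $(10n^2)^{-1}$-neighborhood of $\Omega_n$, and convolve it with a nonnegative mollifier of that radius and of Gevrey class $2$. The resulting function $\psi_n$ takes values in $[0,1]$ and equals $1$ on $\Omega_n$. Its support lies in the union of the $\Omega_m$ with $|m-n|\le1$, and
\[
|\psi_n^{(k)}|\le(Cn^2)^k(k!)^2 .
\]
Define the delay and the force by
\[
H(t,y)=\sum_{n\ge n_0}e^{-n}\psi_n(y)\chi(|t|/T_n),\qquad F(t,x,y)=-iH_t(t,y)U_t(t,x).
\]
Near a point of $\Omega_n$, the force vanishes unless $T_n/2\le|t|\le3T_n$. At those times $n\sim\ell^{1/\beta}\gg\ell L$. Hence every $\p_y^qF$ is negligible in every $\Sigma^m(\R^d)$, uniformly in $y$.

\subsection*{The iteration}
For $j\ge0$ we solve, with $y$ as a parameter,
\begin{equation}\label{scheme}
i\p_tu_j+\Delta_xu_j+f(u_j)=F+\sum_{k=1}^j1_{\{|t|<k^{-20}\}}\,\p_y^2e_{k-1},
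\end{equation}
where $u_j(-T_0)=U(-T_0)$, $e_0=u_0$ and $e_k=u_k-u_{k-1}$. For $y\in\Omega_n$ and $t\le-3T_n$, all $u_j$ equal $U$. Consequently
\begin{equation}\label{nearK}
u_j(t,\cdot,y)=U(t)\qquad\text{if }\varrho(y)\le c\,\ell^{-1/\beta}.
\end{equation}

Fix $y_0\in\Omega_n$. We show that the $u_j$ exist up to $t=0$ and are smooth in $y$ near $y_0$. On $I=[-3T_n,0]$ set
\[
h=H(0,y_0),\quad\tau=|t|+h,\quad U_h(t)=U(t-h),\quad U_*(t)=U(t-H(t,y_0)).
\]
Here $e^{-n}\le h\le5e^{-n}\ll T_n$. Let $G_n$ denote any quantity of the form $\exp(Cn^\alpha)$. Since $\beta>\alpha$, we have $G_n=T_n^{-o(1)}$.

Let $Z$ be the space of continuous maps from $I$ to radial $H^3(\R^d)$, with norm
\[
\|z\|_Z=\sup_I\frac\tau h\|z(t)\|_{3,\tau}.
\]
Let $\mathcal DS$ be the solution of $iz_t+\Delta z+f'(U_h)z=S$ with $z(-3T_n)=0$. Proposition \ref{linear} gives
\begin{equation}\label{duh}
\|\mathcal DS\|_Z\le G_n\int_I\frac\tau h\|S(t)\|_{3,\tau}\,dt .
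\end{equation}
Put $z_j=u_j-U_*$ and $z_{-1}=0$. As $U_*$ does not depend on $y$, \eqref{scheme} is equivalent to
\begin{equation}\label{fix}
z_j=\zeta+\mathcal N(z_j)+\sum_{k=1}^j\mathcal T_k\,\p_y^2(z_{k-1}-z_{k-2}),
\end{equation}
where $\mathcal T_kz=\mathcal D(1_{\{|t|<k^{-20}\}}z)$ and
\begin{align*}
\zeta(y)&=\mathcal D\big[F(\cdot,y)+iH_t(t,y_0)U_t(t-H(t,y_0))\big],\\
\mathcal N(z)&=-\mathcal D\big[f(U_*+z)-f(U_*)-f'(U_h)z\big]=\sum_{q=1}^pB_q(z,\dots,z),
\end{align*}
with $B_q$ real $q$-linear. We estimate these objects using \eqref{prod}, \eqref{Ut} and \eqref{duh}.

The source of $\zeta$ is supported where $\tau$ is comparable to $T_n$, and there $|H_t|\lesssim h/T_n$ and $\|U_t(t)-U_t(t-H)\|_{3,\tau}\le G_nh/T_n^2$. Hence
\[
\|\zeta(y_0)\|_Z\le G_nh/T_n,\qquad\|\p_y^k\zeta(y_0)\|_Z\le G_n(Cn^2)^k(k!)^2\quad(k\ge1).
\]
Next, $U_*=U_h$ for $|t|\le T_n/2$, and $\|U_*-U_h\|_{3,\tau}\le G_nh/T_n$ on the rest of $I$. Hence
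\[
\|B_1\|\le G_nh/T_n,\qquad\|B_q\|\le G_n\int_h^\infty\Big(\frac h\tau\Big)^{q-1}\frac{d\tau}\tau\le G_n\quad(q\ge2).
\]
Finally,
\[
\|\mathcal T_k\|\le G_n\min(k^{-20},T_n)\le G_nT_n^{1/2}k^{-10}.
\]
If $n_0$ is large, Lemma \ref{iter} therefore applies with $r=T_n^{1/8}$ and $\eta=T_n^{1/9}$, for all $n\ge n_0$ and $y_0\in\Omega_n$. In the notation of the Appendix,
\begin{equation}\label{geo}
[z_k-z_{k-1}]_{r_k,Z}\le2^{1-k}\eta\qquad(k\ge0).
\end{equation}
By uniqueness for the Cauchy problem \eqref{scheme} in $H^3$, the functions $u_j$ obtained from different points $y_0$ agree.

\subsection*{The cutoff in $y$}
On $\{\varrho>1\}$ the force does not depend on $y$. So there all $u_j$ equal one function $u^\sharp(t,x)$, which is bounded in $H^3$ up to $t=0$. Take a compactly supported function $\vartheta(y)$ of Gevrey class $2$, with values in $[0,1]$ and equal to $1$ on $\{\varrho\le2\}$.

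From now on we work on a short interval $[-T,0)$. For $\varrho(y)>1$ we redefine $u_j$ by \eqref{scheme}, with $F=0$ and $u_j(-T)=\vartheta(y)u^\sharp(-T)$. This again has the form \eqref{fix}, now with
\[
U_*=U_h=0,\qquad Z=C([-T,0];H^3),\qquad\zeta=\vartheta\,e^{i(t+T)\Delta}u^\sharp(-T).
\]
We have $[\zeta]_{r,Z}\le\eta$ for some $r,\eta$ independent of $T$ and $y_0$. Only $B_p$ is present, $\|B_p\|\lesssim T$, and $\|\mathcal T_k\|\le T^{1/2}k^{-10}$. For small $T$, Lemma \ref{iter} gives \eqref{geo} here too. Both definitions give $u^\sharp$ where $1<\varrho<2$. So they fit together, and all $u_j$ are supported in one compact set of $y$.

\subsection*{Higher norms and the error}
Fix $y_0\notin K$ and let $t$ lie in the corresponding interval, $I$ or $[-T,0)$. For $B=L^\infty(\R^d)$ or $\Sigma^m(\R^d)$, put
\[
S_B(t)=\sum_{k\ge0}(3/2)^k[e_k(t)]_{r_k,B}.
\]
By \eqref{geo} and \eqref{prod}, uniformly in $y_0$,
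\begin{equation}\label{sup}
S_{L^\infty}(t)\le\sup_{\sigma\le t}\|U(\sigma)\|_{L^\infty}+C|t|^{-d/4}\lesssim(L/|t|)^{d/4}.
\end{equation}
For $k\ge1$, the difference $e_k$ has zero initial data and solves
\[
i\p_te_k+\Delta_xe_k=f(u_{k-1})-f(u_k)+1_{\{|t|<k^{-20}\}}\p_y^2e_{k-1}.
\]
Since $[u_j]_{r_k,B}\le S_B$ for $j\le k$, estimate \eqref{tame} and Leibniz's rule give
\[
[f(u_k)-f(u_{k-1})]_{r_k,\Sigma^m}\lesssim S_{L^\infty}^{p-1}[e_k]_{r_k,\Sigma^m}+S_{L^\infty}^{p-2}S_{\Sigma^m}[e_k]_{r_k,L^\infty}.
\]
This also holds for $k=0$, with $u_{-1}=0$. For the term $\p_y^2e_{k-1}$ we use \eqref{loss}, noting that $k^8\le|t|^{-2/5}$ whenever the term is present. Summing Duhamel's formulas, we obtain
\[
S_{\Sigma^m}(t)\le M_m(t)+C_m\int^t\Big(\frac{L(\sigma)}{|\sigma|}+r^{-2}|\sigma|^{-2/5}\Big)S_{\Sigma^m}(\sigma)\,d\sigma .
\]
The integral starts at the left end of the interval. The function $M_m$ bounds the contributions of the data and of $F$, and is moderate uniformly in $y_0$.

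The same inequality holds if we retain only the terms $\p_y^qe_k$ with $q+2k\le N$. These truncated sums are finite, by persistence of regularity. Apply Gronwall's inequality to them and let $N\to\infty$. Since $\int r^{-2}|\sigma|^{-2/5}d\sigma\lesssim1$ over the interval, $S_{\Sigma^m}$ is moderate uniformly in $y_0$.

We also have $r^{-1}\lesssim|t|^{-1/8}$ on the interval. Before it, and for $y\in K$, all $u_j$ equal $U$. Thus for all $m$ and $q$,
\[
(3/2)^k\|\p_y^qe_k(t,\cdot,y)\|_{\Sigma^m}\quad\text{is moderate, uniformly in $k$ and $y$.}
\]
So $\tilde u=\sum_ke_k$ is moderate in every $\Sigma^m(\R^{d+1})$, and its error is
\[
\mathcal R:=i\tilde u_t+\Delta_x\tilde u-\tilde u_{yy}+f(\tilde u)=F-\sum_{k\ge|t|^{-1/20}}\p_y^2e_{k-1}.
\]
As $(2/3)^{|t|^{-1/20}}$ is negligible, $\mathcal R$ is negligible in every $\Sigma^m(\R^{d+1})$.

The function $\tilde u$ has properties (1)--(3) of Theorem \ref{main2}. Indeed, \eqref{nearK} gives (2), the lower bound in $L^\infty$, and
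\[
\|\nabla_x\tilde u\|_{L^2}^2\gtrsim\ell^{-1/\beta}\lambda^{-2}\to\infty .
\]
The first inequality in \eqref{sup} gives the matching upper bound in $L^\infty$. Property (3) follows from \eqref{geo}, because $\tau\ge e^{-n}$ on $\Omega_n$ and $\{\varrho\ge\delta\}$ meets only finitely many $\Omega_n$.

\subsection*{The exact solution}
Let $t_\nu\uparrow0$. Solve \eqref{H} backward in time from $u^\nu(t_\nu)=\tilde u(t_\nu)$. The solution stays Schwartz as long as it stays bounded. Put $v=u^\nu-\tilde u$. While $\|v\|_{L^\infty}\le1$, the energy method gives
\begin{equation}\label{back}
-\frac d{dt}\|v\|_{\Sigma^m}\le C_m\frac L{|t|}\|v\|_{\Sigma^m}+\tilde M_m(t)\|v\|_{\Sigma^{m-1}}+\|\mathcal R\|_{\Sigma^m},
\end{equation}
with $\tilde M_m$ moderate and $\tilde M_0=0$. To see this, expand $f(\tilde u+v)-f(\tilde u)$ into monomials and apply \eqref{tame} to the factors $v$ and $\bar v$. By \eqref{sup}, the terms with no derivative on $\tilde u$ are covered by the first term on the right. So are the commutators of the weights with $\Delta_x-\p_y^2$. All remaining terms are covered by the second.

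Integrating \eqref{back} gives
\[
\|v(t)\|_{\Sigma^m}\le\int_t^{t_\nu}\Big(\frac{\omega(t)}{\omega(\sigma)}\Big)^{C_m}\big(\tilde M_m\|v\|_{\Sigma^{m-1}}+\|\mathcal R\|_{\Sigma^m}\big)\,d\sigma .
\]
By induction on $m$, $v$ is negligible in every $\Sigma^m$, with constants independent of $\nu$. Since $H^2(\R^{d+1})\subset L^\infty$, after shortening $[-T,0)$ we have $\|v\|_{L^\infty}\le1/2$. By continuity, $u^\nu$ exists and satisfies these bounds on all of $[-T,t_\nu]$.

The embeddings $\Sigma^{m+1}\subset\Sigma^m$ are compact, and the equation bounds $\p_tu^\nu$. So a subsequence converges, locally uniformly in time and in every $\Sigma^m$, to a solution $u\in C^\infty([-T,0);\mathcal S)$ of \eqref{H}. The difference $u-\tilde u$ is negligible in every $\Sigma^m$. Hence $u$ inherits (1)--(3), and Theorem \ref{main2} is proved. \qed

\section{Conclusions \& Future Directions}

The bounded radial self-similar profiles of \eqref{2D} are exactly those whose amplitude lies below that of one monotone solution of (D). With a second focusing direction, or with a quintic nonlinearity, almost self-similar singularities also form from Schwartz data.

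Our solutions have an infinitely flat collapse time, and we make no claim that they are stable. They are therefore compatible with the pulse splitting seen for ordinary pulses. It would be interesting to know whether flatness of finite order suffices. The method does not decide whether localized solutions of the 2D cubic equation \eqref{2D} can blow up, since its one-dimensional cross-sections do not collapse.

\section{Appendix: An iteration with loss of two derivatives}

We use a scale of norms with shrinking radii, as in abstract Cauchy--Kovalevskaya theorems \cite{N}. Let $Z$ be a real Banach space and $g$ a smooth $Z$-valued function near $y_0\in\R$. Put
\[
[g]_r=[g]_{r,Z}=\sum_{m\ge0}\frac{r^m}{(m!)^2}\|\p_y^mg(y_0)\|_Z,\qquad r_k=\frac{k+2}{2k+2}\,r .
\]
By Leibniz's rule, $[B(g_1,\dots,g_q)]_r\le\|B\|\prod_j[g_j]_r$ for every bounded multilinear map $B$. We have $1-r_k/r_{k-1}=(k+1)^{-2}$, and $\sup_m(m+2)^4\xi^m\lesssim(1-\xi)^{-4}$ for $0<\xi<1$. Hence there is an absolute constant $C_*$ such that
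\begin{equation}\label{loss}
[\p_y^2g]_{r_k}\le C_*r^{-2}k^8[g]_{r_{k-1}}\qquad(k\ge1).
\end{equation}

\begin{lemma}\label{iter}
Let $\zeta$ be smooth near $y_0$. Let $\mathcal N(z)=\sum_{q=1}^pB_q(z,\dots,z)$, with $B_q$ bounded and $q$-linear on $Z$, and let $\mathcal T_k$ be bounded linear operators on $Z$. Assume that
\[
[\zeta]_r\le\eta,\qquad\sum_qq\|B_q\|(4\eta)^{q-1}\le\tfrac12,\qquad C_*r^{-2}k^8\|\mathcal T_k\|\le\tfrac14\quad(k\ge1).
\]
Then \eqref{fix}, with $z_{-1}=0$, has solutions $z_j$, each smooth near $y_0$, that satisfy \eqref{geo}.
\end{lemma}

\begin{proof}
For $0<r'\le r$, the formal Taylor series at $y_0$ with $[\cdot]_{r'}<\infty$ form a Banach space. On its ball of radius $4\eta$, the map $\mathcal N$ is $\frac12$-Lipschitz. So if $[g]_{r'}\le2\eta$, the equation $z=g+\mathcal N(z)$ has a unique solution in that ball, and the solution is $2$-Lipschitz in $g$.

The operator $\mathrm{Id}-\mathcal N'(z(y_0))$ is invertible. If $g$ is a smooth function, the implicit function theorem therefore gives a smooth solution near $y_0$ with the same value at $y_0$. Its Taylor series is the formal solution, because the equation determines the higher coefficients recursively.

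Taking $g=\zeta$ gives $[z_0]_r\le2\eta$. Suppose that \eqref{geo} holds for $k<j$. By \eqref{loss},
\[
[\mathcal T_k\p_y^2(z_{k-1}-z_{k-2})]_{r_k}\le2^{-k}\eta\qquad(1\le k\le j).
\]
So the inhomogeneous term in \eqref{fix} has $[\cdot]_{r_j}\le2\eta$, and it differs from the preceding one by at most $2^{-j}\eta$. Hence $z_j$ exists and $[z_j-z_{j-1}]_{r_j}\le2^{1-j}\eta$.
\end{proof}

\end{document}
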